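\documentclass[11pt,oneside]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\M}{\mathcal M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\B}{\mathsf B}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Pointwise ergodic theorems along all nested oscillating sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $a(n)$ be any sequence built from real polynomials by finitely many additions, multiplications and compositions with real-analytic periodic functions. We prove that the ergodic averages along $\lfloor a(n)\rfloor$ converge almost everywhere for every $L^p$ function, $p>1$. This covers, for instance,
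\[
\lfloor n\sin(n^2)\rfloor,\qquad \lfloor n\sin(n\sin(n\sin n))\rfloor,\qquad \big\lfloor n^5+n^2e^{\cos(\alpha n^3+n\sin\beta n)}\big\rfloor .
\]
There is no Diophantine condition on any coefficient and no restriction on the depth of nesting. We also prove a Weyl theorem for this class: every such sequence has a limiting distribution modulo one, and a quantitative criterion with polynomial bounds describes the obstructions to equidistribution. The main tools are a Remez inequality for nested analytic functions and an argument of Bombieri--Pila type, which shows that a resonance on many residue classes must come from a global one.
\end{abstract}

\section{Introduction}

\subsection{Historical background and statement of the main theorems}
An integer sequence $(a_n)$ is \emph{universally $L^p$-good} if the averages $\frac1N\sum_{n\le N}f(T^{a_n}\omega)$ converge almost everywhere for every invertible measure-preserving transformation $T$ of a probability space $(\Omega,\mu)$ and every $f\in L^p(\mu)$. Bourgain \cite{Bou} established this property, with $p>1$, for integer parts of real polynomials. Later results cover many Hardy field sequences \cite{BKQW} and some sequences of intermediate growth \cite{DMW}; see also \cite{D1} for the bracket polynomials $n\lfloor n\sqrt k\rfloor$. All of these sequences are eventually monotone.

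The first theorem for oscillating orbits is due to Daskalakis \cite{D2}. It states that $\lfloor P(n)\psi(\alpha n)\rfloor$ is universally $L^p$-good for $p>1$ when $P$ is a non-constant polynomial, $\psi$ is $1$-periodic and real-analytic, and the irrationality exponent of $\alpha$ is less than $1+\sqrt{\deg P+1}$. Such an orbit has one oscillating factor, with a linear phase and a Diophantine frequency. Here we treat every expression that can be formed from the same ingredients.

\begin{definition}[Nested oscillating sequences]
Let $\E$ be the smallest set of sequences $\N\to\R$ that contains the real polynomials, is closed under sums and products, and contains $\psi(a_1,\dots,a_l)$ whenever $a_1,\dots,a_l\in\E$ and $\psi\colon\R^l\to\R$ is real-analytic and $\Z^l$-periodic.
\end{definition}

In particular, $\E$ contains every formula made from $n$, real constants, $+$, $\times$, $\sin$ and $\cos$.

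\begin{theorem}\label{thm:good}
For every $a\in\E$ and $p\in(1,\infty]$, the sequence $(\lfloor a(n)\rfloor)_{n\in\N}$ is universally $L^p$-good.
\end{theorem}

This is the case $D=1$ of the next result.

\begin{theorem}[Maximal and pointwise ergodic theorem]\label{thm:main}
Let $a_1,\dots,a_D\in\E$, let $T_1,\dots,T_D$ be commuting invertible measure-preserving transformations of a probability space $(\Omega,\mu)$, and put
\[
\mathbf A_Nf(\omega)=\frac1N\sum_{n=1}^Nf\big(T_1^{\lfloor a_1(n)\rfloor}\cdots T_D^{\lfloor a_D(n)\rfloor}\omega\big).
\]
For every $p\in(1,\infty]$ and $f\in L^p(\mu)$, the averages $\mathbf A_Nf$ converge almost everywhere, and
\[
\big\|\sup_N|\mathbf A_Nf|\big\|_p\le C(p,a_1,\dots,a_D)\|f\|_p .
\]
\end{theorem}

We make three comments.
\begin{enumerate}
\item[(i)] The range of $p$ is optimal, since $n^2\in\E$ and the squares are not $L^1$-good \cite{BuM}.
\item[(ii)] Avoiding Diophantine conditions matters even for explicit formulas. Nesting creates new frequencies, such as values of the inner functions, whose arithmetic nature is usually unknown.
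\item[(iii)] For its own orbits, \cite{D2} also allows certain smooth non-analytic $\psi$ and proves $r$-variational bounds. We do not extend those two refinements.
\end{enumerate}

Applied to a rotation, such a theorem requires the convergence of exponential sums with phases in $\E$. Recurrence modulo one for oscillating sequences was studied by Furstenberg and Weiss \cite{FW} and by Berend \cite{Be}. Density and uniform distribution were studied by Berend, Boshernitzan and Kolesnik \cite{BK,BBK,BK2}, for sequences such as $P(n)\psi(Q(n))$. We know of no earlier result giving even the existence of the mean of $e^{2\pi i\,n\sin(n\sin n)}$. We prove the following.

\begin{theorem}[Weyl's theorem for $\E$]\label{thm:weyl}\leavevmode
\begin{enumerate}
\item[(a)] Given $a_1,\dots,a_D\in\E$, one can partition $\N$ into finitely many residue classes, on each of which
\[
a_i(n)=\sum_{j=0}^dn^j\psi_{ij}(x(n)).
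\]
Here the $\psi_{ij}$ are real-analytic on a torus $\T^k$, and $x(n)$ is equidistributed in $\T^k$ along every infinite arithmetic progression. Consequently, every $a\in\E$ has a limiting distribution modulo one along every such progression.
\item[(b)] Let $P$ be a non-constant real polynomial, and let $b\in\E$ be bounded and non-constant on every infinite progression. Then $P(n)b(n)$ is equidistributed modulo one along every infinite progression. The ergodic averages along $\lfloor P(n)b(n)\rfloor$ have the same limit as the Birkhoff averages.
\end{enumerate}
\end{theorem}

Part (b) can be iterated. Thus $n\sin(n\sin(\cdots(n\sin n)\cdots))$ is equidistributed at every depth.

All of these results rest on one exponential sum estimate, whose formulation is modeled on the quantitative Leibman theorem of Green and Tao \cite{GT}. Consider a triangular system
\begin{equation}\label{eq:root}
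F_i(n,x)=\sum_{j=1}^dn^j\psi_{ij}(x_1,\dots,x_{i-1}),\qquad x_i(n)=F_i(n,x(n))\bmod 1\qquad(1\le i\le k),
\end{equation}
where the $\psi_{ij}$ are real-analytic and periodic.

\begin{proposition}[Quantitative equidistribution]\label{prop:intro}
Let the $\psi_{ij}$ range over a bounded subset of a finite-dimensional space of real-analytic functions on $\T^k$. There is a constant $C$ such that the following holds for $0<\delta<1/2$ and $N\ge\delta^{-C}$. If $|\sum_{n\le N}e^{2\pi i\,h'\cdot x(n)}|>\delta N$ for some $h'\in\Z^k$ with $0<|h'|\le1/\delta$, then there are $h\in\Z^k$ and $m\in\Z[t]$ with
\[
0<|h|\le\delta^{-C},\qquad\sup_{0\le t\le N,\ x\in\T^k}|h\cdot F(t,x)-m(t)|\le\delta^{-C}.
\]
\end{proposition}

\subsection{Strategy}
We call a triangular system a tower, and a vector $h$ as in Proposition~\ref{prop:intro} a relation.

\subsubsection{Tame functions}
Using a relation to eliminate a variable produces nested analytic functions with large, uncontrolled parameters. Section~\ref{sec:tame} shows that these satisfy Bernstein and Remez inequalities with constants polynomial in the parameters. We resolve the ideal of Taylor coefficients, a device known from the theory of Bautin ideals \cite{FY,Br}.

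\subsubsection{Minor arc analysis}
Section~\ref{sec:minor} treats towers that have no relation of size $K$ and whose non-polynomial part has size $K^{O(1)}$. As in \cite{BK,D2}, we pass to progressions on which an oscillating variable moves slowly. We choose the progressions at random, so that the other variables remain free of relations and the step can be iterated.

\subsubsection{Major arc analysis}
With Liouville coefficients, a relation of size about $K$ can persist up to scales $N$ far beyond any power of $K$. On each residue class the tower then collapses to a smaller one, which might acquire relations of its own. Section~\ref{sec:major} shows that this is rare. We use auxiliary polynomials in the spirit of Bombieri and Pila \cite{BP}, and then play algebraicity against periodicity, as in the method of Pila and Zannier \cite{PZ}.

\subsubsection{Maximal estimates}
The exponential sums need not decay at any prescribed rate, so square functions alone cannot give a maximal inequality. Section~\ref{sec:max} groups the scales by the size $K$ of the smallest relation. Induction on the tower bounds each group by a power of $\log K$ in $L^p$, and bounds its high-frequency part by $K^{-c}$ in $L^2$. Bourgain's theory of polynomial averages is the base of this induction. Section~\ref{sec:end} deduces the main theorems.

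\subsection{Notation}
We write $e(t)=e^{2\pi it}$, $[N]=\Z\cap[1,N]$, $\|t\|_\T=\operatorname{dist}(t,\Z)$, and $|\cdot|$ for the maximum norm.

The functions below come with a \emph{format}, which consists of the data fixed in Definition~\ref{def:tame} together with all dimensions and degrees. The constants $C$, $c>0$ and those implicit in $O(\cdot)$ and $\lesssim$ may depend on the format and on exponents fixed earlier. They never depend on $H,K,N$ or on the particular functions. When an operation is said to preserve a class of functions, the new format depends only on the old one.

We always have $H\ge2$. A quantity is \emph{large} if it is at least $H^C$, with $C$ chosen after all other constants in the argument. So if $K$ is large, factors $H^{O(1)}$ are smaller than every positive power of $K$ in use. In a choice of exponents, $\eps\gg\eps'$ means that $\eps'>0$ is sufficiently small in terms of $\eps$ and all earlier data.

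\section{Estimates for tame functions}\label{sec:tame}

\subsection{Bernstein and Remez inequalities}

\begin{definition}\label{def:tame}
A \emph{template} is a real-analytic function $\Phi(\zeta,\tau)$ on $U\times\R^k$, where $U$ is an open cube containing some $[-1,1]^m$, such that $\Phi$ and each of its partial derivatives is bounded by a power of $2+|\tau|$. Fix a finite list of templates and an exponent $C$. A function $f\colon\R^k\to\R$ is \emph{$H$-tame} if for every $y\in\R^k$ there are $\sigma_y\in\R$, $\zeta\in[-1,1]^m$ and $\Phi$ in the list such that
\begin{equation}\label{eq:tame}
f(y+\eps_y\tau)=\sigma_y\Phi(\zeta,\tau)\quad\text{for all }\tau\in\R^k,\qquad\eps_y=(H+|y|)^{-C}.
\end{equation}
Put $\|f\|=\sup_{[0,1]^k}|f|$. We call $f$ \emph{$H$-moderate} if it is $H$-tame and $\|f\|\le H^C$.
\end{definition}

Since $\Phi(\zeta,\lambda\tau)$ is a template with the extra parameter $\lambda$, one may always decrease $\eps_y$ or increase $H$. A fixed analytic periodic function is moderate. Polynomials of bounded degree are tame, whatever their coefficients.

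\begin{lemma}\label{lem:tame}
There is $J=O(1)$ such that every $H$-tame $f$ has the following properties.
\begin{enumerate}
\item[(a)] $|\partial^\alpha f(y)|\le(H+|y|)^{O_\alpha(1)}\|f\|$ for all $\alpha$ and $y$.
\item[(b)] $\|f\|\le H^{O(1)}\max_{|\alpha|\le J}|\partial^\alpha f(0)|$.
\item[(c)] If $f\ne0$, the set $\{y\in[0,1]^k:|f(y)|\le\eta\|f\|\}$ has measure at most $H^{O(1)}\eta^c$.
\item[(d)] If $g_1,\dots,g_k$ are $H$-moderate, then $f(g_1,\dots,g_k)$ is $H$-tame.
\end{enumerate}
Derivatives, products and real linear combinations of boundedly many $H$-tame functions are $H$-tame.
\end{lemma}

\begin{proof}
\textbf{Step 1: Normalizing the templates.}
We claim that, after changing the list, we may assume
\begin{equation}\label{eq:norm}
\max_{|\alpha|\le J}|\partial_\tau^\alpha\Phi(\zeta,0)|\gtrsim1\qquad(\zeta\in[-1,1]^m).
\end{equation}
The zero template can be replaced by $1$, with $\sigma_y=0$, so let $\Phi\ne0$. The functions $a_\alpha(\zeta)=\partial_\tau^\alpha\Phi(\zeta,0)$ extend holomorphically to a common neighborhood of $[-1,1]^m$. An increasing chain of coherent ideal sheaves is stationary near a compact set \cite[Chapter~5]{GR}. Hence there is $J$ such that, on a smaller real neighborhood $U'$, every $a_\alpha$ is locally $O(\nu^{1/2})$, where $\nu=\sum_{|\alpha|\le J}a_\alpha^2$.

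By resolution of singularities \cite[Section~4]{BM}, the cube $[-1,1]^m$ is covered by finitely many sets $\pi([-1,1]^m)$. Here each $\pi$ is an analytic map from a larger cube into $U'$, and $\nu(\pi(u))$ is a monomial $u^{2\gamma}$ times a positive function. It follows that for $j<\gamma_i$, all the $\tau$-Taylor coefficients of $\partial_{u_i}^j\Phi(\pi(u),\tau)$ vanish on $u_i=0$. By analyticity, this derivative vanishes on $u_i=0$ for every $\tau\in\R^k$. Taylor's formula with integral remainder, in each $u_i$, gives
\[
\Phi(\pi(u),\tau)=u^\gamma\widetilde\Phi(u,\tau),
\]
where $\widetilde\Phi$ is a template satisfying \eqref{eq:norm}. We absorb $u^\gamma$ into $\sigma_y$.

\textbf{Step 2: The inequalities.}
By \eqref{eq:norm} and compactness, $|\sigma_0|\lesssim\|f\|$ and $|\sigma_y|\lesssim\max_{|\alpha|\le J}|\partial^\alpha f(y)|$. The polynomial growth of templates now gives (a) and (b). It also gives $\|f\|\le H^{O(1)}|\sigma_y|$ for $y\in[0,1]^k$.

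Near each point of $[-1,1]^m\times[0,1]^k$, either $\Phi$ or some directional $\tau$-derivative of $\Phi$ is bounded away from zero. By compactness and van der Corput's sublevel set estimate, $\{\tau\in[0,1]^k:|\Phi(\zeta,\tau)|\le\eta\}$ has measure $O(\eta^c)$, uniformly in $\zeta$. Covering $[0,1]^k$ by $H^{O(1)}$ cubes $y+\eps_y[0,1]^k$ proves (c).

\textbf{Step 3: Closure properties.}
Derivatives and products are immediate. For linear combinations, factor out the largest scalar and regard the ratios as new parameters. For (d), write $g_i(y+\eps_y\tau)=\sigma_i\Phi_i(\zeta_i,\tau)$. By Step 2, $|\sigma_i|$ and $|g_i(y)|$ are at most $(H+|y|)^{O(1)}$. We have
\[
g_i(y+\lambda\eps_y\tau)=g_i(y)+\lambda\sigma_i\int_0^1\tau\cdot\nabla_\tau\Phi_i(\zeta_i,s\lambda\tau)\,ds .
\]
Choose $\lambda=(H+|y|)^{-O(1)}$ so that the numbers $\lambda\sigma_i/\eps_{g(y)}$ lie in $[-1,1]$, and regard them and $\lambda$ as new parameters. Substituting into the representation \eqref{eq:tame} of $f$ at $g(y)$ gives a multiple of a composition of templates. Such a composition is a template.
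\end{proof}

Applying (a) after an affine rescaling gives an extension principle for tame $f$:
\begin{equation}\label{eq:ext}
\|f\|\le(H/\eta)^{O(1)}\sup_W|f|\quad\text{for every box $W\subseteq[0,1]^k$ with sides at least $\eta$.}
\end{equation}

A sequence $(x(n))_{n\in[N]}$ in $\T^k$ is \emph{$\delta$-equidistributed} if $N\ge1/\delta$ and $|\sum_{n\in\PP}e(h\cdot x(n))|\le\delta N$ for all progressions $\PP\subseteq[N]$ and all $h\in\Z^k$ with $0<|h|\le1/\delta$. We allow $k=0$. Cutting $[N]$ into short intervals and using Fej\'er means, one obtains
\begin{equation}\label{eq:lip}
\sum_{n\in\PP}\varphi(n/N,x(n))=\sum_{n\in\PP}\int_{\T^k}\varphi(n/N,z)\,dz+O\big(\delta^cN\|\varphi\|_{\rm Lip}\big)
\end{equation}
for Lipschitz $\varphi$ on $[0,1]\times\T^k$, where the norm includes $\sup|\varphi|$.

\begin{lemma}\label{lem:sample}
Let $x$ be $\delta$-equidistributed, and let $f\ne0$ be $H$-tame on $\R\times\T^k$. The proportion of $n\in[N]$ with $|f(n/N,x(n))|\le\eta\|f\|$ is at most $H^{O(1)}(\eta+\delta)^c$.
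\end{lemma}

\begin{proof}
We may assume that $\eta$ is at least a small power of $\delta$. Apply \eqref{eq:lip} to $\varphi=(2-|f|/(\eta\|f\|))_+$, and use Lemma~\ref{lem:tame}(a) and (c).
\end{proof}

\subsection{Towers}
A \emph{phase at scale $N\in\N$} is a function $G\colon\R\times\T^k\to\R$ such that $G(Nu,x)$ is $H$-tame. Put $\|G\|_N=\sup_{[0,N]\times\T^k}|G|$. Lemma~\ref{lem:tame}(a) gives
\begin{equation}\label{eq:bern}
\|\partial_n^j\partial_x^\alpha G\|_N\le H^{O_{j,\alpha}(1)}N^{-j}\|G\|_N .
\end{equation}
The phase has \emph{amplitude at most $S$} if $\|G-p\|_N\le S$ for a real polynomial $p(n)$ of degree at most $d$. It is \emph{anchored} if
\[
G(n,x)=\sum_{j=1}^dn^j\Psi_j(n/N,x)\quad\text{with each $\Psi_j$ $H$-moderate on $\R\times\T^k$.}
\]
All three notions pass to smaller scales, with a uniform format.

A \emph{tower} is a tuple of phases $F=(F_1,\dots,F_k)$ in which $F_i$ depends only on $n,x_1,\dots,x_{i-1}$. Its \emph{orbit} is defined by $x_i(n)=F_i(n,x(n))\bmod1$. A \emph{$K$-relation} at scale $N$ is a vector $h\in\Z^k$ such that
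\[
0<|h|\le K\quad\text{and}\quad\|h\cdot F-m\|_N\le K\quad\text{for some }m\in\Z[n].
\]
The tower is \emph{$K$-free} at scale $N$ if $N\ge K$ and it has no $K$-relation. Relations persist at smaller scales, so freeness persists at larger ones.

We use the polynomial $m$ only when $N$ is large and both $K$ and the amplitudes are $N^{O(1)}$. Then $\deg m=O(1)$, because a monic polynomial of degree $j$ has supremum at least $(N/4)^j$ on $[0,N]$. In particular, $h\cdot F-m$ is a phase.

The next two sections prove the following theorem. Proposition~\ref{prop:intro} follows from the case $H=2$.

\begin{theorem}\label{thm:eq}
If $K$ is large, the orbit of a $K$-free anchored tower is $K^{-c}$-equidistributed.
\end{theorem}

\section{Minor arc estimates}\label{sec:minor}

In this section towers need not be anchored, but their amplitudes are restricted.

\begin{proposition}\label{prop:minor}
Fix $A\ge1$. If $K$ is large, the orbit of a $K$-free tower with amplitudes at most $K^A$ is $K^{-c}$-equidistributed.
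\end{proposition}

\subsection{Key proof ingredients}
We use three classical facts about a real polynomial $g(n)=\sum_{j\le d}\alpha_jn^j$. Here $0<\delta<1/2$, and the constants depend on $d$. For the first two, see \cite[Proposition~4.3 and Lemma~4.5]{GT}; for the third, see \cite{Sch}.
\begin{enumerate}
\item[(W1)] If $|\sum_{n\in[N]}e(g(n))|\ge\delta N$, then some positive integer $q\le\delta^{-O(1)}$ satisfies $\|q\alpha_j\|_\T\le\delta^{-O(1)}N^{-j}$ for $1\le j\le d$.
\item[(W2)] If $N\ge\delta^{-C}$ and $\|g(n)\|_\T\le\eta\le\delta/4$ for at least $\delta N$ values $n\in[N]$, then some positive integer $q\le\delta^{-O(1)}$ satisfies $\|q\alpha_j\|_\T\le\eta\delta^{-O(1)}N^{-j}$ for $0\le j\le d$.
\item[(W3)] For every $\alpha\in\R$ and $Q\ge1$, $\min_{q\in[Q]}\|\alpha q^d\|_\T\lesssim Q^{-c}$.
\end{enumerate}
In (W2), the case $j=0$ follows from the others by evaluating at one of the given $n$.

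\begin{lemma}\label{lem:deriv}
Let $K$ be large, and let $g(n)$ be a $K$-free tower at scale $N$ with one component, of amplitude at most $K^A$. Then $\|g'(n)\|_\T\ge K^c/N$ for all but $K^{-c}N$ values $n\in[N]$.
\end{lemma}

\begin{proof}
Take $1\gg\eps\gg\eps'\gg c$, and suppose that the bound fails for more than $K^{-c}N$ values. Let $b=\lceil\max(d,A)\rceil+2$ and $S=N^{b+1}\|g^{(b+1)}\|_N$. By \eqref{eq:bern}, $S\le K^{A+1}$.

Suppose first that $S\le K^\eps$. The Taylor polynomial $p$ of $g$ of degree $b$ satisfies $\|g-p\|_N\le K^\eps$ and $\|g'-p'\|_N\le K^\eps/N$. Apply (W2) to $p'$ and integrate. This gives $q\le K^{O(c)}$ such that $b!\,qg$ is within $K^{O(\eps)}$ of an integer polynomial on $[0,N]$, contrary to freeness.

Now suppose that $S>K^\eps$, and put $M=\lfloor NK^{-\eps'}\rfloor$. By Lemma~\ref{lem:sample} and averaging, there is $n_0\in[N-M]$ such that $|g^{(b+1)}(n_0)|\ge K^{\eps/2}N^{-b-1}$ and $n_0+[M]$ contains at least $K^{-c}M/2$ of the failing values. On $[0,M]$, the function $g'(n_0+t)$ is within $1/N$ of a Taylor polynomial of degree $O_{\eps'}(1)$, which we take to be at least $b$. By (W2), for some $q\le K^{O_{\eps'}(c)}$,
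\[
\|qg^{(b+1)}(n_0)/b!\|_\T\le K^{O_{\eps'}(c)}N^{-1}M^{-b}\le K^{(b+1)\eps'}N^{-b-1}.
\]
The number on the left has modulus at most $K^{A+2}N^{-b-1}<1/2$, so $\|\cdot\|_\T$ may be replaced by $|\cdot|$. This contradicts the choice of $n_0$.
\end{proof}

\subsection{Main minor arc estimate}

\begin{proof}[Proof of Proposition~\ref{prop:minor}]
We induct on the number $k$ of components of the tower $F$.

\textbf{Step 1: Preliminary reductions.}
It suffices to bound the sums over all of $[N]$. Indeed, consider a progression $n_0+qt$, $0\le t\le N'$, contained in $[N]$, with $N'\ge K^{-c}N$. Suppose that $F(n_0+qt,x)$ has a $K^{1/2}$-relation at scale $N'$, with polynomial $m$. Multiplying by $q^{\deg m}$ and using \eqref{eq:ext} gives a $K^{1/2+O(c)}$-relation for $F$. So the restricted tower is $K^{1/2}$-free when $c$ is small. Shorter progressions are trivial.

Choose $1\gg\eps_0\gg\eps_1\gg\eps_2\gg\eps_3\gg\kappa$, and put
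\[
Q=\lfloor NK^{-\eps_1}\rfloor,\quad L=\lfloor K^{\eps_3}\rfloor,\quad S(h)=\max_i\|\partial_{x_i}(h\cdot F)\|_N,\quad\beta=\beta(n_0)=\partial_nF(n_0,0).
\]
If $0<|h|\le K^{1/4}$ and $S(h)\le K^{1/4}$, then $h\cdot F(\cdot,0)$ is $K^{1/2}$-free. By Lemma~\ref{lem:deriv}, after discarding a proportion $K^{-\eps_0}$ of the $n_0\in[N]$, we have
\begin{equation}\label{eq:beta}
\|h\cdot\beta\|_\T\ge K^{\eps_0}/N\quad\text{whenever }0<|h|\le K^{\eps_0}\text{ and }S(h)\le K^{1/4}.
\end{equation}

We shall choose a nonempty set $\mathcal Q\subseteq[Q]$ and draw $(n_0,q)$ uniformly from $[N-QL]\times\mathcal Q$. The average of a bounded sequence over $[N]$ equals the expectation of its average over $n_0+q[L]$, up to $O(QL/N)$. We describe the orbit on $n_0+q[L]$ by a simpler tower $F^*$ at scale $L$, with amplitudes at most $K^A$. We then show that $F^*$ is $K^\kappa$-free with probability $1-O(K^{-\kappa})$. It will therefore suffice to prove the proposition for $F^*$, with $K^\kappa$ in place of $K$.

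\textbf{Step 2: Making $F_1$ linear.}
Suppose that $F_1$ is a polynomial of degree $b\ge2$ with leading coefficient $\alpha$. If $\|j\alpha\|_\T\le K^{\eps_2}Q^{-b}$ for some $j\in[K^{\eps_2}]$, let $\mathcal Q$ be the set of multiples of $j$ in $[QK^{-\eps_2}]$. Otherwise let $\mathcal Q=\{q\in[Q]:\|\alpha q^b\|_\T\le L^{-b-1}\}$. In both cases $\alpha q^b\equiv\theta\pmod1$ with $|\theta|\le L^{-b-1}$ for $q\in\mathcal Q$.

Let $n_0$ satisfy \eqref{eq:beta}, and let $0<|h|\le K^\kappa$ and $S(h)\le K^{1/8}$. We claim that
\begin{equation}\label{eq:prob}
\mathbb P_{q\in\mathcal Q}\big(\|q\,h\cdot\beta\|_\T\le L^{-1/2}\big)\lesssim L^{-1/2}.
\end{equation}
In the first case this follows from \eqref{eq:beta}, geometric sums and the Erd\H os--Tur\'an inequality. In the second case, (W1) and \eqref{eq:beta} show that $(\alpha q^b,q\,h\cdot\beta)_{q\in[Q]}$ has discrepancy at most $K^{-c\eps_2}\le L^{-b-2}$. This gives \eqref{eq:prob}, and (W1) also shows that $\mathcal Q\ne\emptyset$.

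Define
\[
F_1^*(t)=F_1(n_0+qt)-\alpha q^bt^b,\qquad F_i^*(t,x)=F_i(n_0+qt,x+\theta t^b\mathbf e_1)\quad(i\ge2).
\]
The orbit of $F^*$ is within $1/L$ of $x(n_0+qt)$ on $[L]$, and $\deg F_1^*<b$. If $h$ is a $K^\kappa$-relation for $F^*$, then \eqref{eq:bern} at $t=0$ gives
\[
\sup_x|\nabla_x(h\cdot F)(n_0,x)|\le L\qquad\text{and}\qquad\|q\,h\cdot\beta\|_\T\le L^{-1/2}.
\]
When $S(h)>K^{1/8}$, the first event has probability at most $K^{-c}$, by Lemma~\ref{lem:sample} applied at an $x$ where the supremum $S(h)$ is attained. Otherwise \eqref{eq:prob} applies to the second event. A union bound over $h$ gives the required freeness.

For an arbitrary $F_1$, run the same argument with $\alpha=\theta=0$ and $b=2$. Then replace $F_1^*$ by a Taylor polynomial of sufficiently high bounded degree. Since $QL/N\le K^{-\eps_1/2}$, the error on $[0,L]$ can be made smaller than any fixed power of $1/K$. The $F_i^*$ are $K^{A+1}$-Lipschitz in $x$, so the orbit changes by at most $1/K$, and the new tower is $K^\kappa/2$-free.

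After boundedly many of these reductions, each with its own exponents, we may assume that $F_1(n)=\alpha n+\alpha_0$. If $k=1$, freeness and a geometric sum finish the proof.

\textbf{Step 3: Freezing the first variable.}
Let $k\ge2$ and write $x=(x_1,x')$. By the case $k=1$, the sequence $x_1(n)$ is $K^{-c}$-equidistributed. Choose the exponents of Step 1 afresh. Put $\eta=L^{-2}$, and let $\mathcal Q$ consist of the $q\in[Q]$ for which the fractional part $\theta$ of $q\alpha$ lies in $[\eta,2\eta]$. By \eqref{eq:beta}, $|\mathcal Q|\asymp\eta Q$. With $s=x_1(n_0)$, define
\[
F_i^*(t,x')=F_i(n_0+qt,s+\theta t,x')\qquad(2\le i\le k).
\]
The orbit of $F^*$ is $x'(n_0+qt)$, while $x_1$ varies by $O(1/L)$ on the progression. Characters that involve only $x_1$ have already been handled. So the induction hypothesis completes the proof once we show that $F^*$ is usually free.

Fix $h=(0,h')$ with $0<|h|\le K^\kappa$, and let $G=h\cdot F$. If $h'$ is a $K^\kappa$-relation for $F^*$, then \eqref{eq:bern} gives, for each bounded $j\ge1$,
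\begin{equation}\label{eq:cj}
\sup_{x'}|\nabla_{x'}G(n_0,s,x')|\le L,\qquad\|c_j\|_\T\le L^{1/2-j},\quad\text{where }c_j=\frac{(q\partial_n+\theta\partial_{x_1})^jG(n_0,s,0)}{j!}.
\end{equation}
Put $S_1=\|\partial_{x_1}G(\cdot,\cdot,0)\|_N$. We distinguish three cases.

\emph{Case 1: $\|\nabla_{x'}G\|_N>K^{1/8}$.} By Lemma~\ref{lem:sample}, the first inequality in \eqref{eq:cj} has probability at most $K^{-c}$.

\emph{Case 2: $S_1>K^{\eps_2}$.} Let $j$ be the integer with $\eta^2<S_1\eta^j\le\eta$. Then $\eps_2/(2\eps_3)\le j\le O_{\eps_3}(1)$. A periodic function of mean zero is bounded by the supremum of its derivative, so $\|\partial_{x_1}^jG(\cdot,\cdot,0)\|_N\ge S_1$. By Lemma~\ref{lem:sample}, outside an event of probability $K^{-c(\eps_3)}$ we have $|\partial_{x_1}^jG(n_0,s,0)|\ge\eta S_1$. In that case
\[
\eta^3\le|\theta^j\partial_{x_1}^jG(n_0,s,0)|\le H^{O(1)}\eta .
\]
The mixed terms of $j!\,c_j$ are at most $H^{O(1)}S_1\eta^{j-1}Q/N\le\eta^4$. Since $j>d$, the term $q^j\partial_n^jG$ is at most $K^{A+1-j\eps_1}\le\eta^4$. Hence $L^{-8}\le|c_j|\le1/2$. As $j\ge9$, this contradicts \eqref{eq:cj}.

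\emph{Case 3: neither of the above.} Then $S(h)\le K^{1/7}$ by \eqref{eq:bern}. So \eqref{eq:beta} applies to all nonzero $i\mathbf e_1+i'h$ with $|i|,|i'|\le K^{\eps_1}$, and $(q\alpha,q\,h\cdot\beta)_{q\in[Q]}$ has discrepancy $O(K^{-\eps_1})$. Moreover,
\[
c_1=q\,h\cdot\beta+\lambda\theta+O(K^{-\eps_1/2}),\qquad\lambda=\partial_{x_1}G(n_0,s,0),\quad|\lambda|\le K^{\eps_2}.
\]
The region $\{(\theta,v):\eta\le\theta\le2\eta,\ \|v+\lambda\theta\|_\T\le2L^{-1/2}\}$ is covered by $O(K^{\eps_2})$ rectangles of total area $O(\eta L^{-1/2})$. Thus \eqref{eq:cj} with $j=1$ holds for a proportion $O(L^{-1/2})$ of $\mathcal Q$.

Since $\kappa$ is chosen after $\eps_3$, a union bound over $h$ completes the proof.
\end{proof}

\section{Major arc estimates}\label{sec:major}

\subsection{Splitting a tower along its relations}
Let $F$ be an anchored tower at scale $N$, let $R\le N$ be large, and let $\Lambda\ne0$ be a subspace of $\Q^k$ spanned by $R$-relations. Let $I$ be the set of indices that do not occur as the position of the last nonzero coordinate of a vector in $\Lambda$. Then $|I|<k$, and no nonzero vector in $\Lambda$ is supported on $I$.

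Put the relations in echelon form. For $i\notin I$, this expresses $F_i$ as a rational combination of the $F_j$ with $j\in I$ and $j<i$, plus a rational polynomial, plus a remainder of size $R^{O(1)}$. Thus
\begin{equation}\label{eq:split}
F=\B F_I/q+\rho+y,\qquad F_I=(F_j)_{j\in I},
\end{equation}
with the following properties:
\begin{itemize}
\item $q\le R^{O(1)}$ is a positive integer, $q\rho\in\Z[n]^k$, $\deg\rho=O(1)$ and $\rho(0)=0$;
\item $\B$ is an integer matrix with entries of size $R^{O(1)}$, with $\B_{ij}=0$ for $j>i$;
\item each $y_i$ is a phase depending only on $n,x_1,\dots,x_{i-1}$, with $y_i(0,x)=0$ and $\|y_i\|_N\le R^{O(1)}$.
\end{itemize}
We call \eqref{eq:split} a \emph{splitting of height $R$ along $\Lambda$}. We use the same name for these data at any smaller scale. We may also replace $q$ by a multiple of size $R^{O(1)}$. Note that $y(Nu,x)$ is $H$-tame, because it is a linear combination of the $F_i(Nu,x)$ and polynomials.

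Define $X(n,w)$ recursively by $X_i=w_i+y_i(n,X)$. Then $X(0,w)=w$, and $X(Nu,w)-w$ is periodic in $w$ and $R$-moderate. For a residue $r$ modulo $q$, for $z\in\T^I$, and for any anchored phase $G$, put
\[
X^r(n,z)=X(n,\rho(r)+\B z)\bmod 1,\qquad G^r(n,z)=G(n,X^r(n,z)).
\]
By Lemma~\ref{lem:tame}(d), $G^r$ is anchored with $R$ in place of $H$, in a format independent of $R$. We call the tower $F_I^r/q$ the \emph{$r$th child} of $F$, and denote its orbit by $z^r(n)$. Then
\begin{equation}\label{eq:child}
x(n)=X^r(n,z^r(n))\qquad\text{for }n\equiv r\pmod q .
\end{equation}
Indeed, if $z=F_I(n,x(n))/q$, then \eqref{eq:split} gives $x(n)=X^r(n,z)$. Hence $z$ satisfies the recursion that defines $z^r(n)$.

\begin{proposition}[Few children have new relations]\label{prop:major}
For all $A,B\ge1$ there is $C=C(A,B)\ge A$ with the following property. Let $K$ be large, and let $F$ be a $K$-free anchored tower at a scale $N\ge K^C$, with a splitting of height $K^A$ along $\Lambda$. If every $K^C$-relation of $F$ lies in $\Lambda$, then all but a proportion $K^{-1/C}$ of the children are $K^B$-free.
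\end{proposition}

\subsection{Counting approximate linear relations}

\begin{lemma}\label{lem:curve}
For all $A,\kappa>0$ there is $C$ with the following property. Let $K\ge H^C$ and $K^\kappa\le L\le K$. Let $\Psi(t)$ be a matrix with $s$ columns such that $\Psi(Lu)$ has $H$-tame entries. Suppose that for at least $K^{-1/C}L$ values $t\in[L]$ there is $v_t\in\Z^s\setminus\{0\}$ with $|v_t|+|\Psi(t)v_t|\le K^A$. Then there is a nonzero $v\in\Z[t]^s$, of degree at most $C$ and with coefficients of size at most $K^C$, such that $|\Psi(t)v(t)|\le K^C$ on $[0,L]$.
\end{lemma}

\begin{proof}
We induct on $s$. Call the given values of $t$ good. Put $\delta=K^{-1/C}$ and $M=\lfloor L^{1/(6s+5)}\rfloor$, and choose an integer $b=O(1)$ with $M^b\ge K^{A+1}$. Let $C_1$ be large in terms of $A,b,s$.

If all entries of $\Psi$ are bounded by $K^{C_1}$ on $[0,L]$, take $v=\mathbf e_1$. Otherwise, take a row containing an entry of largest supremum, say in the first column, and divide it by that supremum. This gives a vector $\psi(t)$ with $\sup|\psi_j|\le\sup|\psi_1|=1$, and $|\psi(t)\cdot v_t|\le K^{A-C_1}$ for good $t$.

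By Lemma~\ref{lem:sample}, averaging and \eqref{eq:bern}, there is an interval of length $M$ in $[0,L]$, with integer endpoints, that contains at least $\delta M/2$ good values and on which $|\psi_1|\ge(\delta/H)^{O(1)}$. Translate this interval to $[0,M]$. If $C$ is large enough, then $|\psi_1|\ge1/M$ there, and the quotients $\varphi_j=\psi_j/\psi_1$ satisfy
\[
|\varphi_j^{(i)}|\le ML^{-i}\quad\text{on }[0,M]\qquad(0\le i\le2b).
\]

By the pigeonhole principle there is a nonzero $Q_1\in\Z[t]$, of degree at most $b$ and with coefficients of size at most $M^{6sb}$, such that the first $2b$ Taylor coefficients at $0$ of each $Q_1\varphi_j$, $j\ge2$, are within $M^{-3b}$ of integers. Indeed, there are more than $M^{6sb^2}$ polynomials to distribute among $M^{6(s-1)b^2}$ boxes. Let $Q_j$ be the polynomial with these integers as coefficients. Taylor's theorem gives
\[
|Q_j-Q_1\varphi_j|\lesssim M^{-b}+M^{2b}\cdot M^{6sb+b}\cdot ML^{-b}\lesssim M^{-b}\quad\text{on }[0,M].
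\]
For good $t\in[0,M]$, the integer $\sum_jQ_j(t)v_{t,j}$ is therefore $O(K^{-1}+M^{6sb+b+1}K^{A-C_1})$, so it is zero.

Discard the at most $b$ zeros of $Q_1$. If $s=1$, we have a contradiction. If $s\ge2$, define
\[
W(t)(v_2,\dots,v_s)=\Big(-\sum_{j\ge2}Q_j(t)v_j,\ Q_1(t)v_2,\ \dots,\ Q_1(t)v_s\Big).
\]
For good $t$, the vector $v_t'=(v_{t,2},\dots,v_{t,s})$ is nonzero, and $W(t)v_t'=Q_1(t)v_t$. So the induction hypothesis applies to $\Psi W$ on $[0,M]$ and yields a polynomial vector $v'$. Then $v=Wv'$ is nonzero, and $|\Psi v|\le K^{O(1)}$ on the short interval. By \eqref{eq:ext}, a bound of the same form holds on the original interval.
\end{proof}

\begin{lemma}\label{lem:torus}
For all $A,\eps>0$ there is $C$ with the following property. Let $K\ge H^C$, and let $\Phi$ be a matrix with $s$ columns whose entries are $H$-tame on $\T^k$. Let $\rho$ be a polynomial vector of degree at most $d$ with $q\rho\in\Z[n]^k$ for some $q\in[K^A]$. Suppose that
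\[
\mathcal S=\big\{r\in\Z:\ |v|+|\Phi(\rho(r))v|\le K^A\text{ for some }v\in\Z^s\setminus\{0\}\big\}
\]
has density at least $K^{-1/C}$. Then a single $v\in\Z^s\setminus\{0\}$ satisfies $|v|+|\Phi(\rho(r))v|\le K^C$ on a set of $r$ of density at least $K^{-\eps}$.
\end{lemma}

\begin{proof}
We induct on $k$; the case $k=0$ is trivial. Translating $\Phi$, we may assume $\rho(0)=0$. Take $\eps\gg\eps_1\gg\eps_2\gg\eps_3\gg1/C$.

\textbf{Step 1: The case of a proper subgroup.}
Suppose that $h\cdot\rho=m\in\Z[n]$ for some integer vector $h$ with $0<|h|\le K^{\eps_1}$, say with $h_k>0$. Restrict to a class $r_0$ modulo $h_k$ on which $\mathcal S$ has relative density at least $K^{-1/C}$. On this class $\Phi(\rho(r))=\widetilde\Phi((\rho_i(r)/h_k)_{i<k})$, where
\[
\widetilde\Phi(z)=\Phi\Big(h_kz,\ m(r_0)/h_k-\sum_{i<k}h_iz_i\Big),\qquad z\in\T^{k-1}.
\]
This matrix is $K^{\eps_1}$-tame, in a format independent of $\eps_1$. If $\eps_1$ is small enough, the induction hypothesis with $(A+1,\eps/2)$ finishes the proof. From now on we assume that there is no such $h$.

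\textbf{Step 2: Passing to a curve.}
For each $h$ with $0<|h|\le K^{\eps_2}$, the set of $r$ with $h\cdot\rho'(r)\in\Z$ has density at most $K^{-c\eps_1}$. Otherwise (W2) would give $j\le K^{\eps_1/2}$ with $jh\cdot\rho'\in\Z[n]$, and $d!\,jh$ would be a vector of the kind just excluded. Remove all these sets from $\mathcal S$. Its density is still $\gtrsim K^{-1/C}$, and so is its relative density in some interval of length $\lfloor K^{\eps_2/2}\rfloor$.

Now treat the coefficients of $\rho$ in decreasing order of degree. On a progression of length $L_0$, let $\alpha t^j$ be a highest untreated term. By (W3), some $q_1\le L_0^{1/2}$ has $\|\alpha q_1^j\|_\T\le L_0^{-c}$, with $c\le1/4$. Pass to a subprogression of step $q_1$ and length $\lfloor L_0^{c/j}\rfloor$ that retains at least half the density of $\mathcal S$. On it, the new term of degree $j$ is bounded by $1$ modulo an integer polynomial. Terms treated earlier remain bounded.

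We end with a progression $r_0+q'[L]$, where $K^{\eps_3}\le L\le K$ and $q'\le K^{\eps_2/2}$, in which $\mathcal S$ has relative density $\gtrsim K^{-1/C}$. Moreover,
\[
\rho(r_0+q't)-\gamma(t)\in\Z[t]^k
\]
for a polynomial $\gamma$ that is $O(1)$ on $[0,L]$. Lemma~\ref{lem:curve} applies to $\Psi=\Phi\circ\gamma$ and gives a polynomial vector $v(t)$. By Lemma~\ref{lem:tame}(a),
\begin{equation}\label{eq:oncurve}
|\Phi(\gamma(t))v(t)|\le K^{O(1)}\qquad\text{for all real }0\le t\le L_1:=qK .
\end{equation}

\textbf{Step 3: From the curve to the torus.}
Let $0<|h|\le K^{\eps_2/2}$. If $r=r_0+q't\in\mathcal S$, then $h\cdot\gamma'(t)\equiv q'h\cdot\rho'(r)\not\equiv0\pmod1$. So $h\cdot\gamma$ is a non-constant polynomial with coefficients in $q^{-1}\Z$. By van der Corput's lemma, the integral of $e(h\cdot\gamma)$ over any interval is $O(q)$. Consequently the curve $(t/L_1,\gamma(t))$, $0\le t\le L_1$, is $K^{-c}$-dense in $[0,1]\times\T^k$.

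Each entry $f$ of $\Phi(w)v(L_1u)$ is an $H$-tame function of $(u,w)$, so its Lipschitz constant is at most $H^{O(1)}\|f\|$. Hence \eqref{eq:oncurve} gives $\|f\|\le K^{O(1)}+\|f\|/2$. Choose a bounded integer $t\ge0$ with $v(t)\ne0$. This vector works for every $r$.
\end{proof}

\subsection{Concluding the equidistribution theorem}
We prove Proposition~\ref{prop:major} and Theorem~\ref{thm:eq} together, by induction on $k$. Assume the theorem for towers with fewer than $k$ components.

\begin{proof}[Proof of Proposition~\ref{prop:major}]
Let $h\in\Z^I$, and let $m\in\Z[n]$ have bounded degree and satisfy $m(0)=0$. List $h$ and the coefficients of $m$ in one integer vector $v$, and put
\[
E_v(u,w)=h\cdot F_I(Nu,X(Nu,w))-m(Nu).
\]
For fixed $w$, the function $(u,z)\mapsto E_v(u,w+\B z)$ is $K^A$-tame. Its derivatives of order at most $J$ at the origin form a vector $\Phi(w)v$. By Lemma~\ref{lem:tame}(a) and (b),
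\begin{equation}\label{eq:jets}
K^{-O(1)}|\Phi(w)v|\le\sup_{0\le u\le1,\ z\in\T^I}|E_v(u,w+\B z)|\le K^{O(1)}|\Phi(w)v| .
\end{equation}
The essential point is that $\Phi$ is $H$-tame, and not merely $K^A$-tame. Indeed, since $X(0,w)=w$, the chain rule expresses its entries as polynomials of bounded degree, with constant coefficients, in the derivatives of $F(Nu,x)$ and $y(Nu,x)$ at $(0,w)$.

Suppose that the $r$th child has a $K^B$-relation. Multiply the defining inequality by $q$ and remove the constant term of the polynomial. By \eqref{eq:jets}, this gives $v\ne0$ with $|\Phi(\rho(r))v|\le K^{O(1)}$. The child is anchored, so its Taylor coefficients in $n$ at $0$ are $K^{O(1)}$. By \eqref{eq:bern}, so are the coefficients of $m$, and hence $|v|\le K^{O(1)}$.

Suppose that this happens for more than a proportion $K^{-1/C}$ of the children, and let $\eps>0$ be small. Lemma~\ref{lem:torus}, \eqref{eq:jets} and \eqref{eq:child} give a single $v=(h,m)\ne0$, of size $K^{O_\eps(1)}$, such that
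\[
|h\cdot F_I(n,x(n))-m(n)|\le K^{O_\eps(1)}\quad\text{for at least $K^{-\eps}N/2$ values }n\in[N].
\]
The left side involves only $x_1,\dots,x_{k-1}$, whose orbit is $K^{-c}$-equidistributed by induction. If $\eps$ is small enough, Lemma~\ref{lem:sample} with $\eta=1/K$ gives $\|h\cdot F_I-m\|_N\le K^{O(1)}$.

If $h=0$, then $\|m\|_N\ge N/4$, which is impossible for large $C$. So $h$ is a $K^C$-relation supported on $I$. It does not lie in $\Lambda$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eq}]
By increasing $K$, we may assume that $F$ is not $2K$-free. Let $B_0$ be a large constant, and define
\begin{equation}\label{eq:Ai}
A_0=2,\qquad A_{i+1}=C(A_i,B_0A_i),
\end{equation}
with $C(\cdot,\cdot)$ from Proposition~\ref{prop:major}. Let $C_0$ be large in terms of $A_k$ and $B_0$. If $N<K^{C_0}$, the amplitudes are $K^{O(1)}$ and Proposition~\ref{prop:minor} applies. So assume that $N\ge K^{C_0}$.

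Let $\Lambda_i$ be the span of the $K^{A_i}$-relations. Since $\Lambda_0\ne0$, we have $\Lambda_i=\Lambda_{i+1}$ for some $i<k$. Split $F$ along this space, with height $R=K^{A_i}$. By Proposition~\ref{prop:major} and induction, $z^r$ is $R^{-cB_0}$-equidistributed, with $c$ independent of $B_0$, for all but a proportion $K^{-1/A_{i+1}}$ of the residues $r$.

Fix $\vartheta\in\R^I$ with $\|h\cdot\vartheta\|_\T\gtrsim|h|^{-O(1)}$ for all integer $h\ne0$, and consider the tower
\[
\widetilde F(n,x)=\B\vartheta n+\rho(n)+y(n,x).
\]
It consists of $H$-tame phases of amplitude $R^{O(1)}$. We claim that it is $K$-free. If $h$ is a $K$-relation, comparing linear coefficients gives $\|q\,h\cdot\B\vartheta\|_\T\le R^{O(1)}/N$. This forces $\B^{\mathsf T}h=0$. But then $h\cdot\widetilde F=h\cdot F$, contrary to the freeness of $F$. So by Proposition~\ref{prop:minor}, the orbit $\tilde x$ of $\widetilde F$ is $K^{-c}$-equidistributed.

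For $n\equiv r\pmod q$ we have $\tilde x(n)=X^r(n,\vartheta n)$, and $\vartheta n$ is $N^{-c}$-equidistributed. If $|h|\le K$, the function $e(h\cdot X^r(Nu,z))$ has Lipschitz norm $R^{O(1)}$. Apply \eqref{eq:lip} to it, once along $z^r(n)$ and once along $\vartheta n$. For $B_0$ large, every non-exceptional $r$ and every progression $\PP\subseteq[N]$, this gives
\[
\sum_{n\in\PP,\ n\equiv r}\big(e(h\cdot x(n))-e(h\cdot\tilde x(n))\big)=O\big(N/(qK)\big).
\]
Sum over $r$, and bound the exceptional classes trivially.
\end{proof}

\section{Maximal estimates}\label{sec:max}

Fix a nonnegative Schwartz function $\phi$ on $\R^D$ with compactly supported Fourier transform. Fix also $N_0\in\N$, and let $\mathbb D=\{N_02^j:j\ge0\}$. Constants may depend on $\phi$, $N_0$ and $p$.

A \emph{system} consists of an anchored tower $F$ with $k$ components, anchored phases $G=(G_1,\dots,G_D)$ on $\R\times\T^k$, all at a scale $N_*$, and a residue class $\PP$ of modulus $q_0\le H$. For $N\in\mathbb D\cap[H,N_*]$, put
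\[
\mm_N(\xi)=\widehat\phi(\xi)\,\frac{q_0}N\sum_{n\in\PP\cap[N]}e\big(\xi\cdot G(n,x(n))\big).
\]
Only bounded $\xi$ matter, and for these $(F,\xi\cdot G)$ is an anchored tower with $k+1$ components. The Fourier multiplier operator $\mm_N(\partial)$ is convolution with a positive kernel of mass $O(1)$.

For any family $\mathfrak n=(\mathfrak n_N)$ of multipliers, let $\M_p(\mathfrak n)$ be the norm of $f\mapsto\sup_N|\mathfrak n_N(\partial)f|$ on $L^p(\R^D)$. By Plancherel's theorem,
\begin{equation}\label{eq:sq}
\M_2(\mathfrak n)^2\le\sup_\xi\sum_N|\mathfrak n_N(\xi)|^2 .
\end{equation}

\begin{proposition}\label{prop:max}
Every system has the following properties, uniformly in $N_*$.
\begin{enumerate}
\item[(i)] $\M_p(\mm)\lesssim(\log H)^{O(1)}$ for $1<p\le\infty$.
\item[(ii)] Let $K$ be large, and let $E_K$ be the set of $(N,\xi)$ such that $(F,\xi\cdot G)$ is $K$-free at scale $N$. There is a family $\mm'$ that agrees with $\mm$ on $E_K$ and satisfies $\M_2(\mm')\le K^{-c}$.
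\end{enumerate}
\end{proposition}

\begin{proof}
We first treat polynomial systems, meaning that $k=0$ and $G$ is a polynomial. We then treat $k=0,1,2,\dots$ in turn.

\textbf{Step 1: Polynomial systems.}
We use Bourgain's theory \cite{Bou}, in the multidimensional form of Mirek and Trojan \cite[Theorem~D and Section~3]{MT}. The maximal function along $(n,\dots,n^d)$ is bounded on $\ell^p(\Z^d)$ for $p>1$. Since $G(r+q_0t)$ is an affine function of $(t,\dots,t^d)$, transference \cite{Cal} gives (i).

For (ii), we need the approximation
\[
\frac1N\sum_{n\le N}e\Big(\sum_{j\le d}\theta_jn^j\Big)=\sum_{s\ge0}\nu_N^s(\theta)+O(N^{-c}),\qquad\nu_N^s(\theta)=\sum_{a/q}S(a/q)\,\mathcal I_N(\theta-a/q)\,\eta_s(\theta-a/q).
\]
Here $a/q$ runs over the points of $\T^d$ of exact order $q\in[2^s,2^{s+1})$. The Gauss sums satisfy $|S(a/q)|\lesssim2^{-cs}$, the translated smooth cutoffs $\eta_s$ have disjoint supports, and $\mathcal I_N(\beta)=\int_0^1e(\sum_j\beta_j(Nu)^j)\,du$. The dyadic maximal function of $\nu_N^s$ has norm $O(2^{-cs})$ on $\ell^2(\Z^d)$. The same bound holds over $\mathbb D$, because $\sum_j|\mathcal I_{N_02^j}-\mathcal I_{2^j}|^2\lesssim1$.

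Expand $1_\PP$ in characters. This writes $\mm_N/\widehat\phi$ as a combination of $q_0$ of the above sums, where $\theta$ is the coefficient vector of $\xi\cdot G$ plus a multiple of $\mathbf e_1/q_0$. By transference, the terms with $2^{s+1}>K^{1/4}$ contribute $O(q_0K^{-c})$ to $\M_2$.

On $E_K$ we have $N\ge K$, and $\max_jN^j\|\theta_j-a_j/q\|_\T\ge K^{1/2}$ whenever $q\le K^{1/4}$; otherwise $q_0q$ would be a $K$-relation. Also $|\mathcal I_N(\beta)|\lesssim(\max_jN^j|\beta_j|)^{-1/d}$. So the remaining terms and the error, once multiplied by $1_{E_K}$, contribute $O(q_0K^{-c})$ by \eqref{eq:sq}. This proves (ii).

\textbf{Step 2: Removing the last variable.}
If $k\ge1$, let $F^-=(F_1,\dots,F_{k-1})$ and $G^-=G|_{x_k=0}$. If $k=0$, let $F^-$ be empty, and let $G^-$ be the Taylor polynomial of $G$ at $0$, of a degree that bounds the degrees of the polynomials in all relations. The proposition is known for the system $(F^-,G^-,\PP)$. Call its multipliers $\mm_N^-$.

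The difference $G-G^-$ vanishes at $n=0$. By Lemma~\ref{lem:tame}(a) and (b), its derivatives at the origin provide $O(1)$ vectors $v_i\in\R^D$ and bounded integers $j_i\ge1$ such that
\[
H^{-O(1)}\lambda_N(\xi)\le\|\xi\cdot(G-G^-)\|_N\le H^{O(1)}\lambda_N(\xi),\qquad\lambda_N(\xi)=\max_iN^{j_i}|\xi\cdot v_i| .
\]
If $R\le N$ is large, then
\begin{equation}\label{eq:h0}
\text{$(F,\xi\cdot G)$ has an $R$-relation $(h,h_0)$ with $h_0\ne0$ only if $\lambda_N(\xi)\le R^2$.}
\end{equation}
For $k\ge1$, this is because $h\cdot F-m$ does not depend on $x_k$. For $k=0$, apply \eqref{eq:bern} to the derivatives of order exceeding the degree chosen for $G^-$.

Let $l(N)$ be the largest integer $l\ge1$ such that $F$ is $2^l$-free at scale $N$, or $0$ if there is none. By \eqref{eq:h0}, the tower $(F,\xi\cdot G)$ is $\min(2^{l(N)},\lambda_N(\xi)^{1/3})$-free whenever this number is large. Theorem~\ref{thm:eq} gives the second and third of the following bounds, and the first is immediate:
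\begin{equation}\label{eq:ptw}
|\mm_N-\mm_N^-|\le H^{O(1)}\lambda_N,\qquad|\mm_N|\le H^{O(1)}\min(2^{l(N)},\lambda_N)^{-c},\qquad|\mm_N|\le K^{-c}\ \text{on }E_K.
\end{equation}

Take a smooth $\varphi$ with $1_{[-1,1]}\le\varphi\le1_{[-2,2]}$, and for $s\in\Z$ put
\[
\chi_{N,s}(\xi)=\prod_i\varphi(2^{-s}N^{j_i}\xi\cdot v_i),\qquad\Delta_{N,s}=\chi_{N,s}-\chi_{N,s-1}.
\]
The operators $\chi_{N,s}(\partial)$ are dominated by a composition of one-dimensional Hardy--Littlewood maximal operators. So multiplying a family by $\chi_{N,s(N)}$ increases $\M_p$ by at most a constant factor.

On the support of $\Delta_{N,s}$ we have $\lambda_N\asymp2^s$. For given $\xi$ and $s$, this occurs for $O(1)$ scales. Telescope the product defining $\Delta_{N,s}$, and use the one-dimensional Littlewood--Paley and Fefferman--Stein inequalities. This gives
\begin{equation}\label{eq:LP}
\Big\|\Big(\sum_N|\Delta_{N,s}(\partial)f|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p\qquad(1<p<\infty),
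\end{equation}
uniformly in $s$ and the $v_i$.

\textbf{Step 3: A bound with logarithmic loss.}
We claim that
\begin{equation}\label{eq:crude}
\M_p\big(\mm_N1_{l(N)\le l}\big)\lesssim l^{O(1)}\qquad\text{when $2^l$ is large.}
\end{equation}
There are $O(l)$ scales below $2^{Cl}$, and each contributes $O(1)$. If other scales remain, then $F$ has a $2^{l+1}$-relation at the largest of them. Split along this relation, with $q$ a multiple of $q_0$. By \eqref{eq:child},
\begin{equation}\label{eq:avg}
\mm_N=\mathbb E_r\,\mm_N^r,
\end{equation}
where $r$ runs over the classes modulo $q$ contained in $\PP$, and $\mm^r$ belongs to the system $(F_I^r/q,\,G^r,\,r+q\Z)$. These systems have fewer components, and have $2^{O(l)}$ in place of $H$. So \eqref{eq:crude} follows from (i) by induction.

\textbf{Step 4: A power saving at high frequencies.}
We claim that there is an integer $C_1=O(1)$ such that the families
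\[
\mathfrak h_N^l=\mm_N(1-\chi_{N,C_1l})1_{l(N)=l}
\]
satisfy
\begin{equation}\label{eq:high}
\M_2(\mathfrak h^l)\le2^{-cl}\qquad\text{when $2^l$ is large.}
\end{equation}
In this step, write $K=2^l$. Define $A_0,\dots,A_k$ by \eqref{eq:Ai}, using the format of $(F,\xi\cdot G)$, and take $C_1>2A_k$ sufficiently large. The $O(l)$ scales below $K^{C_1}$ are handled by \eqref{eq:ptw} and \eqref{eq:sq}. If $k=0$, there are no others.

At any remaining scale $N$, let $\Lambda_i(N)$ be the span of the $K^{A_i}$-relations of $F$. These spaces are nonzero, increase with $i$ and decrease with $N$. So the scales fall into $O(1)$ intervals, on each of which $\Lambda_i(N)=\Lambda_{i+1}(N)=\Lambda$ for a fixed $i<k$ and a fixed $\Lambda$. Fix one such interval. At its largest scale, split $F$ along $\Lambda$, with height $R=K^{A_i}$ and with $q_0\mid q$. Then \eqref{eq:avg} holds throughout the interval. The same data split $(F,\xi\cdot G)$ along $\Lambda\times\{0\}$, with children $(F_I^r/q,\ \xi\cdot G^r/q)$.

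For $\xi\in\operatorname{supp}\widehat\phi$, let $N(\xi)$ be the least scale in the interval with $\lambda_N(\xi)>K^{C_1}$, if there is one. The factor $1-\chi_{N,C_1l}(\xi)$ vanishes unless $N(\xi)$ exists and $N\ge N(\xi)$. By \eqref{eq:h0}, at scale $N(\xi)$ the tower $(F,\xi\cdot G)$ is $K$-free, and all its $K^{A_{i+1}}$-relations lie in $\Lambda\times\{0\}$.

Let $Z_r$ be the Borel set of $\xi$ for which $N(\xi)$ exists and the $r$th child is not $R^{B_0}$-free at that scale. Proposition~\ref{prop:major} gives
\[
\mathbb E_r1_{Z_r}(\xi)\le q_0K^{-c}\qquad\text{for every }\xi .
\]
If $\xi\notin Z_r$ and $N\ge N(\xi)$, then $(F_I^r/q,\ \xi\cdot G^r)$ is $R^{B_0}/q$-free at scale $N$. For large $B_0$, the inductive case of (ii) lets us replace $\mm^r$ at these points by a family with $\M_2\le1/K$. On $Z_r$ we use (i) instead. Thus, over our interval,
\[
\big\|\sup_N|\mathfrak h_N^l(\partial)f|\big\|_2\lesssim K^{-1}\|f\|_2+l^{O(1)}\,\mathbb E_r\|1_{Z_r}\widehat f\|_2\lesssim\big(K^{-1}+l^{O(1)}(HK^{-c})^{1/2}\big)\|f\|_2 .
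\]
This proves \eqref{eq:high}.

\textbf{Step 5: Proof of (i).}
For any integer $s_0\le0$, we have
\begin{equation}\label{eq:dec}
\mm_N=\mm_N^-\chi_{N,s_0}+\sum_{s\in\Z}\mathfrak n_N^s+\mathfrak h_N^{l(N)},\qquad
\mathfrak n_N^s=\begin{cases}(\mm_N-\mm_N^-)\Delta_{N,s},&s\le s_0,\\ \mm_N\Delta_{N,s}1_{s\le C_1l(N)},&s>s_0.\end{cases}
\end{equation}
Take $s_0=0$. By interpolation with $L^\infty$, we may assume $1<p<2$. The first term is handled by induction. For the last term, use \eqref{eq:crude} when $l(N)\le C\log H$. For larger $l$, interpolating \eqref{eq:crude} with \eqref{eq:high} gives $\M_p(\mathfrak h^l)\lesssim2^{-cl}$, which is summable.

For the middle terms we use the bootstrap of Duoandikoetxea and Rubio de Francia \cite{DR}. Put $\mathcal K=1+\M_p(\mm)+\M_p(\mm^-)$. This is finite, because there are finitely many scales. By positivity, the map $(f_N)\mapsto(\mm_N(\partial)f_N)$ has norm $O(1)$ on $L^1(\ell^1)$ and at most $\mathcal K$ on $L^p(\ell^\infty)$. So its norm on $L^{p_1}(\ell^2)$ is $O(\mathcal K^{1/2})$, where $2/p_1=1+1/p$ and $1<p_1<p$. The same holds for $\mm^-$.

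Together with \eqref{eq:LP}, this gives $\M_{p_1}(\mathfrak n^s)\lesssim\mathcal K^{1/2}$. By \eqref{eq:sq} and \eqref{eq:ptw}, we also have $\M_2(\mathfrak n^s)\lesssim\min(1,H^{O(1)}2^{-c|s|})$. Interpolating and summing over $s$ yields
\[
\mathcal K\lesssim(\log H)^{O(1)}+\mathcal K^{1/2}\log H,
\]
and (i) follows.

\textbf{Step 6: Proof of (ii).}
Use \eqref{eq:dec} with $s_0=-\lfloor\log_2K\rfloor$. If $(N,\xi)\in E_K$ and $\chi_{N,s_0}(\xi)\ne0$, then $\|\xi\cdot(G-G^-)\|_N\le1$, so $(F^-,\xi\cdot G^-)$ is $K/2$-free. Also $l(N)\ge|s_0|$ on $E_K$. Hence $\mm$ agrees on $E_K$ with
\[
\mm_N'=(\mm^-)_N'\,\chi_{N,s_0}+1_{E_K}\sum_s\mathfrak n_N^s+\sum_{l\ge|s_0|}\mathfrak h_N^l,
\]
where $(\mm^-)'$ is supplied by (ii) at level $K/2$. The first and last terms have $\M_2\lesssim K^{-c}$, by induction and by \eqref{eq:high} respectively. By \eqref{eq:sq} and \eqref{eq:ptw}, the $s$th middle term has $\M_2\lesssim K^{-c}$ if $|s|<|s_0|$, and $\M_2\le H^{O(1)}2^{-c|s|}$ otherwise. Summing over $s$ proves (ii).
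\end{proof}

\section{Proof of Theorems~\ref{thm:weyl} and \ref{thm:main}}\label{sec:end}

Call a phase \emph{basic} if it has the form $\sum_{j=1}^dn^j\psi_j(x)$ with the $\psi_j$ analytic on a torus. It is anchored at every scale, with $H=2$. Any finite family $a=(a_1,\dots,a_D)$ in $\E$ can be written as
\begin{equation}\label{eq:form}
a(n)=G(n,x(n))+\psi(x(n)),
\end{equation}
where $G$ is basic, $\psi$ is analytic, and $x$ is the orbit of a basic tower $F$ as in \eqref{eq:root}. Indeed, towers can be concatenated, and this form is preserved by sums and products. To compose with a periodic function, append the components of $G$ to the tower.

A basic tower is \emph{free} if $h\cdot F\notin\Z[n]$ for all integer $h\ne0$. A free tower is $K$-free at all sufficiently large scales, for each $K$. Otherwise a single $h$ would be a $K$-relation for arbitrarily large $N$. The coefficient of $n^j$ in $h\cdot F$ would then be uniformly within $O(KN^{-j})$ of an integer, and so would be an integer constant. By Theorem~\ref{thm:eq}, the orbit of a free tower is equidistributed along every infinite progression.

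\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
If the tower in \eqref{eq:form} is not free, then \eqref{eq:split} holds with $y=0$ and $|I|<k$. The children are basic and have fewer components. Iterating, we obtain finitely many residue classes, on each of which \eqref{eq:form} holds with a free tower. This proves the first assertion of (a).

For a bounded sequence, equidistribution forces $G=0$ in such a representation. Applying this to $\cos2\pi ja$ and $\sin2\pi ja$ shows that $e(ja(n))$ has a mean along every progression, for each $j\in\Z$. This completes (a).

For (b), write $b(n)=\psi(x(n))$ on one of the classes. The function $\psi$ is non-constant. After deleting unused final variables, we may assume that it depends on $x_k$. For real $\xi\ne0$, the tower $(F,\ \xi(P(n)-P(0))\psi(x))$ is then free, since no $F_i$ depends on $x_k$. Hence
\[
e(\xi P(n)b(n))=e\big(x_{k+1}(n)+\xi P(0)\psi(x(n))\big)
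\]
has mean zero along every progression in the class. This gives equidistribution of $a=Pb$.

Finally, write $e(\theta\lfloor a\rfloor)=e(\theta a)e(-\theta\{a\})$ and approximate the last factor by trigonometric polynomials in $a$. It follows that $e(\theta\lfloor a(n)\rfloor)$ has mean zero for $\theta\notin\Z$. By the spectral theorem, the ergodic averages converge in $L^2$ to the projection onto the invariant functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1: The maximal inequality.}
In \eqref{eq:form}, the vector $\lfloor a(n)\rfloor-G(n,x(n))$ is bounded. Choose $\phi$ with $\phi\ge1$ on a sufficiently large ball. For $f\ge0$ on $\Z^D$, put $\tilde f(t)=f(\lfloor t\rfloor)$. Then
\[
f\big(\lfloor t\rfloor-\lfloor a(n)\rfloor\big)\le(\phi*\tilde f)\big(t-G(n,x(n))\big).
\]
By positivity, dyadic $N$ suffice. Proposition~\ref{prop:max}(i), with $N_*\to\infty$, gives the maximal inequality on $\Z^D$. Transference \cite{Cal} gives it on $\Omega$. It remains to prove convergence for bounded $f$.

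\textbf{Step 2: Convergence for flows.}
Let $F$ be a free basic tower, let $G$ be a vector of basic phases, and let $\PP$ be a residue class. Let $(U^t)$ be a measure-preserving flow on a probability space, with $t$ in the target space of $G$. Define $\mm_N(U)$ by the spectral theorem. We claim that for every $g\in L^2$, the functions $\mm_N(U)g$ converge almost everywhere along $\mathbb D$, to a limit independent of $N_0$. By Proposition~\ref{prop:max}(i) and transference, it suffices to prove this for a set of $g$ with dense span.

Let $\mathcal R$ be the set of $\xi$ for which $(F,\xi\cdot G)$ is not free. Since $F$ is free, $\mathcal R$ is a countable union of cosets of $V=\{\xi:\xi\cdot G\equiv0\}$. If the spectral measure of $g$ is carried by one coset $\xi_0+V$, then
\[
\mm_N(U)g=\Big(\frac{q_0}N\sum_{n\in\PP\cap[N]}e\big(\xi_0\cdot G(n,x(n))\big)\Big)\,\widehat\phi(U)g .
\]
This converges by Theorem~\ref{thm:weyl}(a).

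Suppose instead that the spectral measure of $g$ is carried by $O\setminus\mathcal R$, where $O$ is an open ball. Fix a large $K$, and let $O_N$ be the set of $\xi\in O$ for which $(F,\xi\cdot G)$ is $K$-free at scale $N$. For large $N$ this set is open, since only finitely many pairs $(h,m)$ can give a relation. The sets $O_N$ increase and cover $O\setminus\mathcal R$. So there are $N_1$ and $\chi\in C_c^\infty(O_{N_1})$, with $0\le\chi\le1$, such that $\|g-\chi(U)g\|_2\le1/K$.

For $N\ge N_1$ we have $\mm_N\chi=\mm_N'\chi$, with $\mm'$ from Proposition~\ref{prop:max}(ii). The multipliers $\mm_N\chi$ have Schwartz kernels, so their maximal bound transfers to the flow. Hence
\[
\big\|\limsup_{N\in\mathbb D}|\mm_N(U)g|\big\|_2\lesssim K^{-c}\|g\|_2+K^{-1}.
\]
Letting $K\to\infty$ proves the claim.

Now let $g$ be bounded with compact spectrum. Choose $\phi$ so that $\widehat\phi$ does not vanish on that spectrum, and apply the claim to $\widehat\phi(U)^{-1}g$. We find that
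\begin{equation}\label{eq:flow}
\frac1N\sum_{n\in\PP\cap[N]}g\circ U^{G(n,x(n))}
\end{equation}
converges almost everywhere along every $\mathbb D$, to one limit. Consecutive elements of $\{N_02^j:N_0\le M,\ j\ge0\}$ eventually have ratio $1+O(1/M)$. As $g$ is bounded, \eqref{eq:flow} converges almost everywhere along all $N$.

\textbf{Step 3: Removing the floor.}
Apply the reduction from the proof of Theorem~\ref{thm:weyl} to the $a_i$ and the $\cos2\pi a_i$ together, and fix one of the resulting classes $\PP$. On $\PP$ we have \eqref{eq:form} with $F$ free, and $\cos2\pi a_i(n)$ is an analytic function of $x(n)$. If this function is identically $1$, replace $a_i$ by $a_i+1/2$, which does not change $\lfloor a_i\rfloor$ on $\PP$. Otherwise it equals $1$ only on a null set. In either case, the upper density of $\{n\in\PP:\|a_i(n)\|_\T\le\eps\}$ tends to $0$ with $\eps$.

Write $T^m=T_1^{m_1}\cdots T_D^{m_D}$. Let $\kappa$ be the convolution of $1_{[0,1)^D}$ with a nonnegative Schwartz approximate identity whose Fourier transform has compact support. The function $\sum_m|\kappa-1_{[0,1)^D}|(t-m)$ is bounded by $2$. As the approximate identity concentrates, it tends to $0$ uniformly on $\{t:\min_i\|t_i\|_\T\ge\eps\}$. It therefore suffices to prove almost everywhere convergence of
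\[
\frac1N\sum_{n\in\PP\cap[N]}\sum_{m\in\Z^D}\kappa(a(n)-m)f(T^m\omega).
\]
Expand $\kappa(t+\psi(x))=\sum_{h\in\Z^k}\kappa_h(t)e(h\cdot x)$. The $\kappa_h$ have compactly supported Fourier transforms, and their Schwartz seminorms decay rapidly in $h$. So it suffices to prove, for each $h$, convergence at $s=0$ of
\begin{equation}\label{eq:last}
\frac1N\sum_{n\in\PP\cap[N]}e(h\cdot x(n))\sum_m\kappa_h\big(s+G(n,x(n))-m\big)f(T^m\omega).
\end{equation}

On $\Omega\times[0,1)^D\times\T$, consider the $\R^{D+1}$-flow and the function
\[
U^{(t,t')}(\omega,s,z)=\big(T^{\lfloor s+t\rfloor}\omega,\{s+t\},z+t'\big),\qquad g(\omega,s,z)=e(z)\sum_m\kappa_h(s-m)f(T^m\omega).
\]
The function $g$ is bounded and has compact spectrum. With $(G,h\cdot F)$ in place of $G$, the average \eqref{eq:flow} is $e(z)$ times \eqref{eq:last}. By Step 2 and Fubini's theorem, for almost every $\omega$ the averages \eqref{eq:last} converge for almost every $s\in[0,1)^D$. They are Lipschitz in $s$, uniformly in $N$, so they also converge at $s=0$. Summing over the finitely many classes $\PP$ completes the proof.
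\end{proof}

\end{document}
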